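# On Convergence to the Gibbs Distribution. The Klein–Gordon Equation Coupled to Point Rotators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a complex Klein–Gordon field in $\mathbb R^3$ coupled to infinitely many polarizable point rotators, placed on a randomly displaced lattice. The system is closed, Hamiltonian and nonlinear, and has no ultraviolet cutoff. Let $\mu_t$ be the distribution of the solution at time $t$. We assume that $\mu_0$ is translation-invariant and has finite entropy per unit volume relative to a thermal reference measure of temperature $T$. We prove that $\mu_t$ converges to the canonical Gibbs distribution $g_T$ as $t\to\infty$ outside a set of times of density zero, and that $g_T$ is the only stationary measure in this class. The proof shows that the ultraviolet modes of the field act as a thermostat. It combines an entropy bound over a long time window, a prediction estimate for the free field, and Gaussian integration by parts.

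## 1. Introduction

This paper concerns the approach to thermal equilibrium of radiation interacting with matter. Since Kirchhoff and Planck, one expects matter to redistribute energy among the modes of the field. The distribution $\mu_t$ of a random solution should then forget its initial spectrum:
$$\mu_t\to g_T,\qquad t\to\infty, \tag{1.1}$$
where $g_T$ is a canonical Gibbs distribution (CGD). Dudnikova, Komech, Kopylova and Suhov [6] pose (1.1) for locally coupled field–matter systems as an open problem, and point to the ultraviolet divergence of the energy as an obstacle. For the linear Klein–Gordon equation (KGE) with mixing initial data they prove convergence to a Gaussian measure. That limit remembers the initial spectrum and is not canonical. The same happens for harmonic crystals [7] and for a crystal coupled linearly to a field [5].

For nonlinear systems, the published results of type (1.1) known to us are of two kinds. The first treats initial measures that are absolutely continuous with respect to equilibrium. Examples are the theorem of Jakšić and Pillet [12] on a particle coupled to a wave field, and the recent mixing theorem for KdV [23]. The second treats translation-invariant measures of finite specific entropy, but adds random noise to the dynamics [10, 20]. Without noise, the assertion that all such stationary measures are Gibbsian is called *macroscopic ergodicity*. It is a central open problem of the subject; see [1, 21].

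We prove macroscopic ergodicity, and (1.1) along almost all times, for the following system without noise:
$$\ddot u=\Delta u-m^2u+4\pi\sum_{j\in\mathbb Z^3}z_j(t)\,\delta_{x_j},\qquad z_j=r_je^{i\theta_j},\quad r_j\in\mathbb R, \tag{1.2}$$
$$\alpha r_j=\operatorname{Re}(e^{-i\theta_j}f_j),\qquad \ddot\theta_j=r_j\operatorname{Im}(e^{-i\theta_j}f_j). \tag{1.3}$$
Here $u(x,t)\in\mathbb C$, $x\in\mathbb R^3$, $m>0$, and
$$f_j=\lim_{x\to x_j}\big(u(x)-z_jG(x-x_j)\big),\qquad G(x)=e^{-m|x|}/|x|.$$
Thus the point $x_j$ carries a rotator which is polarized along its axis by the local field $f_j$, and is turned by the resulting torque. For fixed angles this is a standard point interaction. Nonlinear point interactions with finite total energy are studied in [19, 14].

The initial measure may be far from equilibrium throughout space. It need not be Gaussian or mixing, and neither a small perturbation nor a scaling limit is involved. The restrictions are discussed in Section 2.4.

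The proof has three steps.

**I.** The measures $\mu_t$ have uniformly bounded local entropy. Hence their time averages have stationary limit points.

**II.** In every limit point the momenta $p_j=\dot\theta_j$ are Maxwellian and independent of all other variables.

**III.** A stationary measure with this property is $g_T$.

This scheme is that of [10, 20], where step II is supplied by the added noise. Here it comes from the field itself, by the following mechanism.

At the point $x_j$ a thermal field looks like a planar white noise in time. The rotator reflects one linear polarization and transmits the other. Let $I^{\rm in}$ and $I^{\rm out}$ be the imbalances between the two circular polarizations, at frequencies of order $N$, in the incoming and outgoing waves. Each fluctuates on the scale $\sqrt N$. Reflection interchanges the circular polarizations, and the rotation leaves a remainder:
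$$I^{\rm in}+I^{\rm out}\approx p_j .$$
Conversely, a change of $I^{\rm in}$ exerts a torque. Suppose that the incoming wave were independent of the past, and the outgoing wave of the future. For a function $\phi$ of the state after the scattering, integration by parts at $T=1$ would give $E[\phi I^{\rm in}]\approx E[\partial_{p_j}\phi]$ and $E[\phi I^{\rm out}]\approx0$. Hence $E[p_j\phi]=E[\partial_{p_j}\phi]$, which is Maxwell's law. This pairing of the two time directions resembles the Lyons–Zheng decomposition [15].

In a closed system the independence has to be proved, with precision $o(N^{-1/2})$. The relative entropy per site of the trajectory in a time window of length $\tau$ is bounded uniformly in $\tau$. For suitable $\tau$, prolonging the window therefore adds entropy $O(1/(\tau\log\tau))$, so the process continues almost as in equilibrium. In equilibrium, a record of length $\tau$ does not predict frequencies $N\gg\tau\sqrt{\log\tau}$. Both facts apply in the range
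$$\tau\sqrt{\log\tau}\ll N\ll\tau\log\tau .$$

Section 2 states the results. Section 3 constructs the dynamics and proves I. Sections 4–7 prove II, and Section 8 proves III. Section 9 completes the proofs.

## 2. Main results

### 2.1. Notation

We make two assumptions on the system.

**E1.** $x_j=j+\eta_j$, where the $\eta_j$ are i.i.d. with a bounded density supported in $|\eta|\le1/8$.

**E2.** $\alpha\ge\alpha_0$, where $\alpha_0=\alpha_0(m)$ is fixed in Section 2.2.

For $a,b\in\mathbb C$ put $a\cdot b=\operatorname{Re}\bar ab$ and $a\times b=\operatorname{Im}\bar ab$. Put $n_j=e^{i\theta_j}$, $n_j^\perp=in_j$, $G_j=G(\cdot-x_j)$, $G_{jk}=G(x_j-x_k)$ for $j\ne k$, and $G_{jj}=0$. Throughout, $\kappa$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

A state is $X=(\eta,q,u,v)$. Here $q_j=(r_j,\theta_j,p_j)$ has polynomial growth in $j$, and $u$, $v=\dot u$ are tempered distributions. Set
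$$Y=\Big(u-\sum_jz_jG_j,\ v\Big),\qquad \psi=u-\sum_jz_j\,\kappa(8|\cdot-x_j|)\,G_j .$$
Let $\mathcal H$ be the real Hilbert space with norm
$$\|(\varphi,v)\|^2=\frac1{4\pi}\int\big(|v|^2+|\nabla\varphi|^2+m^2|\varphi|^2\big)dx .$$
The energy of (1.2)–(1.3) is $\frac12\|Y\|^2+H(q)$, where
$$H(q)=\frac12\sum_j(p_j^2+\alpha r_j^2)-\frac12\sum_{j,k}G_{jk}\,z_j\cdot z_k .$$

A *cube* $Q$ is always a union of unit cells centred at lattice points. The $\sigma$-algebra $\mathcal B_Q$ is generated by $(\eta_j,q_j)_{j\in Q}$ and the restrictions of $u,v$ to the interior of $Q$. A functional is *local* if it is measurable with respect to some $\mathcal B_Q$. We write $\operatorname{Ent}_Q$ for relative entropy on $\mathcal B_Q$.

### 2.2. The Gibbs measure

Let $\gamma_T$ be the Gaussian measure formally proportional to $e^{-\|Y\|^2/2T}$. Under the CGD $g_T$:

- $\eta$ has the law E1;
- given $\eta$, the configuration $q$ has the Gibbs distribution for $H/T$, with reference measure $\prod dr_j\,d\theta_j\,dp_j$;
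- $Y$ is independent of $(\eta,q)$ and has law $\gamma_T$.

The conditional density of $z_j$ is proportional to $|z|^{-1}\exp(-\alpha|z-b|^2/2T)$ for some $b\in\mathbb C$. Its variance is at most $CT/\alpha$, uniformly in $b$. Hence the Dobrushin coefficients for the Wasserstein distance are at most $CG_{jk}/\alpha$.

Choose $\alpha_0$ so large that the matrices $(CG_{jk}/\alpha)$ and $(G_{jk}/\alpha)$ have row sums below $1/2$, even with a small exponential weight. By [4, 9], the Gibbs distribution with polynomially bounded moments is then unique, and its covariances decay exponentially. In particular, $g_T$ is ergodic under lattice shifts.

We also use a simpler reference measure $\lambda_T$. Under it $\eta$ has the law E1, $r_j$ and $p_j$ are $N(0,T)$, $\theta_j$ is uniform, $(\psi,v)$ has law $\gamma_T$, and all these variables are independent.

### 2.3. Main assumptions and results

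We assume that the initial measure $\mu_0$ has the following properties.

**S0.** The marginal of $\eta$ is the law E1.

**S1.** $\mu_0$ is invariant under shifts by $\mathbb Z^3$.

**S2.** There are $T>0$ and $h_0<\infty$ such that $\operatorname{Ent}_Q(\mu_0|\lambda_T)\le h_0|Q|$ for all cubes $Q$.

In Section 3 we construct the solution $X(t)$, $t\in\mathbb R$, as a measurable function of $X(0)$ defined $\mu_0$-almost everywhere. Its distribution is $\mu_t$.

**Theorem A.** *Let E1–E2 and S0–S2 hold. Then, for every bounded local functional $\Psi$,*
$$\frac1S\int_0^S\big|\mu_t(\Psi)-g_T(\Psi)\big|\,dt\to0,\qquad S\to\infty .$$
*Consequently there is a set of times of density zero outside which $\mu_t(\Psi)\to g_T(\Psi)$ for all such $\Psi$.*

**Theorem B.** *Let E1–E2 hold and fix $T>0$. Then $g_T$ is stationary and satisfies S0–S2, and it is the only such measure.*

### 2.4. Remarks on the conditions. An example

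i) Take a sample of $\lambda_T$ and add to $(\psi,v)$ any independent translation-invariant random field with finite mean energy density. The Cameron–Martin formula and convexity of entropy give S2. This covers all the fields of [6], of arbitrary size, superposed on thermal radiation. Under the free KGE their spectrum survives in the limit. By Theorem A, the rotators erase it.

ii) Condition S2 says that the very high frequencies have temperature $T$. They have infinite heat capacity, and so they determine the final temperature. Data of finite total energy density are not covered.

iii) We do not remove the exceptional set of times, and we obtain no rate. The condition E2 serves for stability of the energy and uniqueness of $g_T$. Randomness of the positions is used only through the two lemmas of Section 4. A perfect lattice has standing waves that vanish at all its sites and never thermalize.

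We give the proofs for $T=1$ and drop this index. Other values of $T$ change only constant factors.

## 3. Random solution. Compactness of the family $\mu_t$

### 3.1. Reduction to the points $x_j$

Let $U(t)$ be the free Klein–Gordon group. Let $\xi_j(t)$ be the value at $(x_j,t)$ of the free wave with data $Y$. It is a distribution in $t$, and we write $\xi_j(h)=\int h\cdot\xi_j\,dt$.

Under $\gamma$, the real and imaginary parts of the free wave are independent. Their covariance $\mathcal C(x,t)$ is the free wave with data $(G,0)$. With $\hat h(\omega)=\int he^{-i\omega t}dt$,
$$\hat{\mathcal C}(x,\omega)=\frac{2\sin\big(|x|\sqrt{\omega^2-m^2}\big)}{|\omega||x|}\,1_{|\omega|>m},\qquad \mathcal C(x,t)=G(x)\ \text{ for }|t|<|x| . \tag{3.1}$$
Moreover $\mathcal C(0,t)=2\delta_0(t)+\sigma(t)$, where $\sigma$ is even and smooth on $[0,\infty)$, and $\hat\sigma=O(\omega^{-2})$.

Equation (1.2) is equivalent to
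$$Y(t)=U(t)Y-\sum_k\int_0^tU(t-s)\big(G_k\,dz_k(s),\,0\big). \tag{3.2}$$
For $0<t\le\delta\le1/16$ this gives
$$f_j=\dot W_j-\dot z_j+b_j,\qquad \dot W_j=\xi_j+\sum_kG_{jk}z_k(0),\qquad b_j(t)=-\int_0^t\sigma(t-s)\,dz_j(s), \tag{3.3}$$
where $W_j(0)=0$. On this interval $\dot W_j$ is the value at $x_j$ of the free wave with data $(\psi,v)$. Under $\lambda$ it is therefore independent of $(\eta,q)$. The law of $W_j$ is equivalent to that of a planar Brownian motion with variance $2t$ in each component.

Omitting $j$, we can write (1.3) as
$$dr=n\cdot(dW+b\,dt)-\alpha r\,dt,\quad d\theta=p\,dt,\quad dp=r\,n^\perp\!\cdot(dW+b\,dt)-r^2p\,dt. \tag{3.4}$$
The Itô and Stratonovich readings coincide. The equation for $r$ is linear with bounded coefficients. Given $r$ and $\theta$, the equation for $p$ is linear. Hence there is a unique strong solution, and it does not explode.

The solution also has a pathwise description. Let $A(t)=\frac12\int_0^tW\times dW$, defined as the uniform limit over dyadic polygonal approximations. Put $w_1=n\cdot W$, $w_2=n^\perp\!\cdot W$, and
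$$y_1=r-w_1,\qquad y_2=p-A-y_1w_2-\tfrac12w_1w_2 . \tag{3.5}$$
The stochastic differentials cancel in $dy_1$ and $dy_2$. Thus $\dot y_1,\dot y_2,\dot\theta$ are smooth functions of $(q,W,b)$. After an integration by parts, $b$ is a bounded linear functional of the path $z$. So (3.4) is an ordinary integro-differential equation depending smoothly on the continuous paths $(W,A)$.

This defines $X(t)$ for $0\le t\le\delta$, for almost all data. Negative times are obtained from the reversal $(p,v)\mapsto(-p,-v)$. The signal that drives the reversed state at time $\delta$ is $\dot W^*(t)=\dot W^{\rm out}(\delta-t)$, where by (3.2)
$$\dot W^{\rm out}(t)=\dot W(t)-2\dot z(t)-\int_0^\delta\sigma(t-s)\,dz(s). \tag{3.6}$$
We denote its area by $A^*$.

### 3.2. Finitely many rotators

Keep the field in all of $\mathbb R^3$, but only the rotators in a finite set $\Lambda$. Let $g_\Lambda$ and $\lambda_\Lambda$ be the corresponding versions of $g$ and $\lambda$.

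**Lemma 3.1.** *The measure $g_\Lambda$ is invariant.*

*Proof.* We may take $\delta$ small. On $L^2((0,\delta)\times\Lambda)$ the covariance of $\xi$ is the invertible operator $\mathcal C=2+\mathcal K^++\mathcal K^-$. Here $\mathcal K^\pm$ are the retarded and advanced parts of the kernel with entries $\sigma(t-s)$ and $G_{jk}$. Put $\dot B=\xi-\mathcal K^+\dot z$. Then (3.4) becomes
$$dr_j=n_j\cdot dB_j-\partial_{r_j}H\,dt,\qquad dp_j=r_jn_j^\perp\!\cdot dB_j-(r_j^2p_j+\partial_{\theta_j}H)\,dt .$$
If $B$ were Brownian, this would be a non-explosive diffusion with generator
$$\mathcal L=\sum_j\Big[\partial_{r_j}^2-\partial_{r_j}H\,\partial_{r_j}+r_j^2(\partial_{p_j}^2-p_j\partial_{p_j})+p_j\partial_{\theta_j}-\partial_{\theta_j}H\,\partial_{p_j}\Big]. \tag{3.7}$$
Its adjoint in $L^2(e^{-H}dq)$ is obtained by $p\mapsto-p$. So its stationary path law $P_0$ is invariant under reversal. The path $q$ determines $B$. Reversal, apart from reflecting time, replaces $\dot B$ by $\dot B-2\dot z$ and $\xi$ by $\xi-\mathcal C\dot z$.

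Let $P$ be the law of the path $q$ under $g_\Lambda$. Girsanov's formula and the formula for equivalent Gaussian measures give
$$\log\frac{dP}{dP_0}=-\tfrac12\langle\mathcal K^+\dot z,\dot B\rangle-\tfrac14\|\mathcal K^+\dot z\|^2+\tfrac12\big\langle\xi,(\tfrac12-\mathcal C^{-1})\xi\big\rangle+\text{const}.$$
The first term may be read in the Stratonovich sense, since the correction is constant. The third is a continuous functional of $\int\xi$, since the second derivatives of the kernel of $\frac12-\mathcal C^{-1}$ are measures.

Thus the right side is the limit of the same expression for polygonal approximations of $(B,z)$. For those it equals $\frac14\|\dot B\|^2-\frac12\langle\xi,\mathcal C^{-1}\xi\rangle+\text{const}$. Under reversal this changes by
$$\langle\mathcal K^+\dot z,\dot z\rangle-\tfrac12\langle(\mathcal K^++\mathcal K^-)\dot z,\dot z\rangle=0 .$$

Hence $P$ is invariant under reversal, and $(q(\delta),\xi-\mathcal C\dot z)$ has the law of $(q(0),\xi)$. By (3.2), $\xi-\mathcal C\dot z$ is the signal of $U(-\delta)Y(\delta)$. The component of $Y$ independent of $\xi|_{(0,\delta)}$ is the same in $U(-\delta)Y(\delta)$. Since $U$ preserves $\gamma$, the lemma follows. $\square$

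### 3.3. Entropy bounds

We use repeatedly the inequality
$$E_\nu\Psi\le\operatorname{Ent}(\nu|\nu')+\log E_{\nu'}e^\Psi . \tag{3.8}$$

**Lemma 3.2.** *Let $\Lambda$ be the set of lattice points of a cube, and $\nu$ a measure for the finite system.*

*i) Each of $\operatorname{Ent}(\nu|g_\Lambda)+|\Lambda|$ and $\operatorname{Ent}(\nu|\lambda_\Lambda)+|\Lambda|$ is at most a constant times the other.*

*ii) If the unit neighbourhoods of subcubes $Q_i$ overlap at most $n$ times, then $\sum_i\operatorname{Ent}_{Q_i}(\nu|\lambda)\le Cn\operatorname{Ent}(\nu|\lambda_\Lambda)$.*

*Proof.* i) The difference between $(\psi,v)$ and $Y$ has squared $\mathcal H$-norm at most $C\sum r_j^2$. By the Cameron–Martin formula, a small multiple of $|\log(dg_\Lambda/d\lambda_\Lambda)|$ has exponential moment at most $e^{C|\Lambda|}$ under both measures. Apply (3.8).

ii) We use the dual form of the Gaussian Brascamp–Lieb inequality [3, Theorem 1(i)]. If orthogonal projections in a Gaussian space satisfy $\sum P_i\le n'$, then the entropies of the corresponding marginals sum to at most $n'$ times the total entropy. Represent the $(\eta_j,q_j)$ as functions of independent Gaussians. For the field, take cutoffs $\chi_i$ equal to $1$ on $Q_i$. Then $\sum\|P_iw\|^2\le\sum\|\chi_iw\|^2\le Cn\|w\|^2$ for $w\in\mathcal H$. $\square$

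Given a large cube $Q$, extend $\mu_0|_{\mathcal B_Q}$ to the finite system by the conditional law of $\lambda_\Lambda$. We call this the *truncated system*. By Lemmas 3.1 and 3.2 its solution exists for all times, and its entropy relative to $g_\Lambda$ stays at most $C|\Lambda|$.

Propagation has speed one. So the truncated solutions agree with each other away from $\partial Q$, and they define $X(t)$ for the infinite system. Locally, $X(t)$ is a local function of $X(0)$.

**Proposition 3.3.** *For all $t$ and $Q$, $\operatorname{Ent}_Q(\mu_t|\lambda)\le C|Q|$. Every sequence of averages $\bar\mu_S=S^{-1}\int_0^S\mu_t\,dt$ with $S\to\infty$ has a subsequence converging on all bounded local functionals. The limit is stationary and satisfies S0–S2.*

*Proof.* Tile a much larger cube by translates of $Q$, and apply Lemma 3.2 and S1. The local densities are then uniformly integrable, so the Dunford–Pettis theorem gives a convergent subsequence. Entropy is lower semicontinuous, and (3.8) gives second moments, hence temperedness. Finally, $\Psi(X(t))$ is a bounded local functional whenever $\Psi$ is. This gives stationarity. $\square$

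## 4. Two properties of the random array

In Sections 4–7 the parameter $S$ tends to infinity, and $\Lambda$ is the set of lattice points in a cube of side $S^2$. We put
$$\sqrt S\le\tau\le S,\qquad \tau'=30a_0\tau,\qquad N=\tau(\log S)^{3/4},\qquad N_0=C_0\sqrt{\tau\log S}. \tag{4.1}$$
Here $a_0\ge1$ is the absolute constant in (5.2) below, and $C_0$ is large.

Define the matrix $K(\omega)$, indexed by $\Lambda$, by
$$\big(2+K(\omega)\big)_{jk}=\kappa(|x_j-x_k|/\tau')\,\hat{\mathcal C}(x_j-x_k,\omega).$$
By (3.1), $\|K\|\le C\tau^2$. For $|\omega|\ge1$, each column of $K(\omega)$ has norm at most $C\sqrt\tau/|\omega|$. Let $\varrho(x)$ be the sum of the densities of all the $x_j$. It is bounded and periodic.

**Lemma 4.1.** *There are events $\Omega_S$, depending on $\eta$ only, whose probabilities tend to $1$ and on which*
$$\|K(\omega)\|\le\frac{N_0}{2|\omega|}+\frac CS\qquad\text{for all }|\omega|\ge N_0 .$$

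*Proof.* The diagonal is $O(\omega^{-2})$, so consider the off-diagonal part $K^0$. Fix $|\omega|\ge N_0$ and put $\mathsf k(x)=\kappa(|x|/\tau')\hat{\mathcal C}(x,\omega)$. The squared row norms of $K^0$, the number $\|\mathsf k\|_{L^2}^2$, and the supremum of the spatial Fourier transform of $\mathsf k$ are all $O(\tau/\omega^2)$. The last bound follows by one integration by parts in $|x|$. Let $a$ be a large multiple of $\tau/\omega^2$.

For a uniformly random subset $\Lambda'\subset\Lambda$, the mean of $B=1_{\Lambda'}K^01_{\Lambda\setminus\Lambda'}$ is $K^0/4$. We estimate $B$ for fixed $\Lambda'$. For independent operators $0\le X_i\le1$ of finite rank, the matrix Chernoff bound [22] states that
$$E\operatorname{tr}\big(e^{\sum X_i}-1\big)\le\operatorname{tr}\big(e^{2\sum EX_i}-1\big).$$

Given the $x_k$ with $k\notin\Lambda'$, the rows of $B$ are independent. The conditional mean of $B^*B$ is at most $\sup\varrho$ times the Gram matrix of the functions $\mathsf k_k=\mathsf k(\cdot-x_k)\in L^2(\mathbb R^3)$. That matrix has the same nonzero eigenvalues as $\sum_k\mathsf k_k\otimes\mathsf k_k$, which is again a sum of independent terms. Two applications of the Chernoff bound give
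$$E\operatorname{tr}\big(e^{B^*B/a}-1\big)\le\operatorname{tr}(e^D-1),\qquad D=\frac Ca\sum_kE\,\mathsf k_k\otimes\mathsf k_k .$$
Here $\operatorname{tr}D\le C|\Lambda|$ and $\|D\|\le Ca^{-1}\sup|\hat{\mathsf k}|^2\le C$. By Jensen's inequality,
$$E\exp\big(c\,\omega^2\|K^0\|^2/\tau\big)\le C|\Lambda| .$$

Take a union bound over a net of spacing $S^{-7}$ in $N_0\le|\omega|\le S^3$, using $\|\partial_\omega K^0\|\le C\tau^3$. For $|\omega|\ge S^3$ use $\|K^0\|\le C\tau^2/|\omega|$. $\square$

**Lemma 4.2.** *For almost every $\eta$ the following holds. If $w$ solves the free KGE with tempered data, and $w(x_j,\cdot)$ is constant for every $j\in\mathbb Z^3$, then $w=0$.*

*Proof.* A static tempered solution is zero. We may therefore replace $w$ by $\dot w$ convolved in time with a band-limited Schwartz function. Then $w$ is smooth, polynomially bounded, vanishes at all $x_j$, and has frequencies in a bounded interval.

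Let $R$ be a large integer. A smooth partition of unity in $\omega$ with step $1/R$ writes $w(\cdot,t)$ as a sum of $O(R)$ functions $w_a$, each vanishing at all $x_j$. Put $h_a=\chi(\cdot/R)w_a$, where $\hat\chi\in C_0^\infty$ and $\chi(0)=1$. The spectrum of $h_a$ lies in a fixed bounded shell $\Sigma_a$ of volume $O(1/R)$. The $L^2$-norm of $h_a$ on $|x|\ge R^2/2$ is $O(R^{-\infty})$.

Let $e_x$ be the reproducing kernel for $L^2$-functions with spectrum in $\Sigma_a$, so that $\|e_x\|^2\le C/R$. Consider
$$\sum_{|j|\le R^2}\big(e_{x_j}\otimes e_{x_j}-E\,e_{x_j}\otimes e_{x_j}\big).$$
Its summands are independent and have norm $O(1/R)$. Its variance has norm $O(1/R)$ and trace $O(R^4)$. By the operator Bernstein inequality [17, Theorem 3.1 and §3.2], its norm exceeds $R^{-1/4}$ with probability at most $CR^5e^{-c\sqrt R}$. By Borel–Cantelli, almost surely this does not occur for any $a$ once $R$ is large.

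Testing on $h_a$ gives $\int\varrho|h_a|^2\le R^{-1/4}\|h_a\|^2+O(R^{-\infty})$. The Logvinenko–Sereda theorem [11] gives $\int\varrho|h_a|^2\ge c\|h_a\|^2$, with $c$ independent of $R$. Hence $\|h_a\|=O(R^{-\infty})$. Summing over $a$ gives $w(\cdot,t)=0$. $\square$

An injective Borel map between standard Borel spaces has a Borel inverse on its image. Hence $Y$ is a measurable function of $\eta$ and the functionals $\xi_j(\dot h)$, $h\in C_0^\infty(\mathbb R)$. These functionals are local, by (3.1).

## 5. Prediction of high frequencies

For $h=(h_j)_{j\in\Lambda}$ define $Jh\in\mathcal H$ by $\langle Jh,Y\rangle=\sum_j\xi_j(h_j)$. Let $\Pi$ be the orthogonal projection onto the closure of $\{Jh:\operatorname{supp}h\subset[-\tau,0]\}$. Fix a real $\chi\in C_0^\infty(0,\delta)$ with $\int\chi^2=1$, and put $\chi_l(t)=\chi(t)e^{ilt}$ for integers $N\le|l|\le2N$.

**Proposition 5.1.** *There are $\epsilon_S\to0$ such that the following holds on $\Omega_S$. If $\zeta_j=\sum_lc_{jl}\chi_l$ with $c_{jl}\in\mathbb C$, then*
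$$\|\Pi J\zeta\|\le\epsilon_S|c| .$$
*If only one component $\zeta_j$ is nonzero, then $\|\Pi J\zeta\|\le\epsilon_SN^{-1/2}|c|$.*

*Proof.* Let $h$ be supported in $[-\tau,0]$. We must bound $\langle J\zeta,Jh\rangle$ in terms of $\|Jh\|$. By (3.1), for $h',h''$ supported in a common interval of length $\tau'$,
$$\langle Jh',Jh''\rangle=\langle h',(2+K)h''\rangle_{L^2}+O(e^{-c\tau})\|h'\|\|h''\|, \tag{5.1}$$
where $K$ acts as a Fourier multiplier.

*Step 1.* Nazarov's uncertainty principle [18] gives an absolute constant $a_0$ such that
$$\|h\|^2\le e^{a_0\tau N_0}\int_{|\omega|\ge2N_0}|\hat h|^2d\omega . \tag{5.2}$$

Put $n=\lceil a_0\tau N_0\rceil$. Define $M(\omega)$ by letting $1-M$ be the convolution of $1_{[-3N_0/2,\,3N_0/2]}$ with the probability density proportional to $\big(\omega^{-1}\sin(6\omega/N_0)\big)^{2n}$. Then $0\le M\le1$. Moreover $M\le e^{-n}$ for $|\omega|\le N_0$, and $1-M\le e^{-n}$ for $|\omega|\ge2N_0$. As a multiplier, $M$ enlarges supports by at most $13a_0\tau$ on each side.

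By (5.1) and Lemma 4.1,
$$\|Jh\|^2\ge\|JMh\|^2\ge(1-o(1))\|Mh\|^2-C\tau^2e^{-2n}\|h\|^2 .$$
By (5.2) the last term is $o(\|Mh\|^2)$. Hence
$$\|Mh\|\le2\|Jh\|,\qquad\|h\|\le e^{n}\|Jh\| . \tag{5.3}$$

*Step 2.* We have $\|J(1-M)\zeta\|=O(N^{-\infty})|c|$. Therefore
$$\langle J\zeta,Jh\rangle=2\langle\zeta,Mh\rangle+\langle K\zeta,Mh\rangle+O(N^{-\infty})|c|\,\|Jh\| .$$
By Lemma 4.1, $\|K\zeta\|=o(1)|c|$. If $\zeta$ has one component, the column bound gives $\|K\zeta\|\le C\sqrt\tau N^{-1}|c|=o(N^{-1/2})|c|$. In view of (5.3), only $\langle\zeta,Mh\rangle$ remains.

*Step 3.* The function
$$\Theta(\omega)=\Big(\frac{\omega-2N_0}{\omega+2N_0}\Big)^{in}$$
is bounded and analytic in the upper half-plane. So $\Theta h$ is supported in $t\le0$. On the real axis, $|\Theta|=e^{-\pi n}$ for $|\omega|<2N_0$, and $\Theta=e^{i\beta(\omega)}$ with real $\beta$ for $|\omega|>2N_0$. By (5.3), $\|\Theta h\|\le C\|Jh\|$. Also
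$$\langle\chi_l,Mh_j\rangle=\langle\Theta\chi_l,\Theta h_j\rangle+O(N^{-\infty})\big(\|Mh_j\|+\|\Theta h_j\|\big),$$
for the complex scalar products.

For $|\omega|\ge N/2$, (4.1) gives
$$\beta'=O(\tau N_0^2/N^2)=O\big((\log S)^{-1/2}\big),\qquad\beta''=o(1/N).$$
Hence $\Theta\chi_l$ is within $o(1/N)$, in $L^2$, of a unimodular multiple of $\chi_l(\cdot+\beta'(l))$. For large $S$ that function is supported in $t>0$, so it is orthogonal to $\Theta h_j$. There are $O(N)$ values of $l$. By Cauchy–Schwarz, $|\langle\zeta,Mh\rangle|=o(N^{-1/2})|c|\,\|Jh\|$. $\square$

## 6. The high-frequency flux at one rotator

In this section we omit $j$. Fix a real odd $F\in C_0^\infty$, supported in $1<|s|<2$, with $\int F(s)s^{-1}ds=\pi/2$. For a path $W$ on $[0,\delta]$ put
$$Z_l(W)=\frac1{\sqrt{2\pi}}\int\bar\chi_l\,dW,\qquad I(W)=\frac12\sum_lF(l/N)|Z_l|^2,\qquad \dot V=\frac1{\sqrt{2\pi}}\sum_lF(l/N)Z_l\chi_l,$$
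with $V(0)=0$. Let $V_A$ be the derivative of the area $A$ when $W$ is shifted in the direction $V$.

Extend paths by constants outside $[0,\delta]$, and define
$$[f]_N^2=N^2\int_0^{1/N}\|f(\cdot+s)-f\|_{L^2}^2\,ds,\qquad\|f\|_N=\max\big(\|f\|_\infty,[f]_N\big).$$
We use four elementary properties.

- Smooth functions act in a locally Lipschitz way in $\|\cdot\|_N$, uniformly in $N$.
- The seminorm $[f]_N$ is at most the total variation of $f$.
- For the Itô processes below, $[f]_N^2$ tends in probability to half the quadratic variation.
- Mollification gives $f=f^<+f^>$ with
$$\|\dot f^<\|_{L^2}\le CN^{1/2}[f]_N,\qquad\|f^>\|_{L^2}\le CN^{-1/2}[f]_N . \tag{6.1}$$

Restrict $q(0)$ to a bounded set, and assume $\|W\|_N,\|A\|_N\le3$. For small $\delta$, the equation for the variables (3.5) is solved by contraction. The path $q$ is then a Lipschitz function of $(W,A)$, in both $\|\cdot\|_\infty$ and $\|\cdot\|_N$, uniformly in $N$ and $\delta$. The same holds for $W^*$, by (3.6), and for $A^*$, by (3.5) for the reversed path.

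A shift of $\dot W$ by $h\in L^2$ changes $A$ by terms of bounded variation and by products of paths. It therefore changes $(W,A)$ by $O(\|h\|+\|h\|^2)$ in $\|\cdot\|_N$.

**Lemma 6.1.** *On the set just described, the following hold with constants that may depend on $\chi$ but not on $N$. Limits are in $\lambda$-probability as $N\to\infty$.*

*i) $\sum_l|Z_l|^2\le CN$ and $\|V\|_N+\|V_A\|_N\le C$. Uniformly in $t$, $V(t)\to0$ and $V_A(t)\to\int_0^t\chi^2$.*

*ii) $I(W)+I(W^{\rm out})$ is bounded and tends to $\int\chi^2p\,dt$.*

*Proof.* For the limits we may assume that $W$ is Brownian.

i) The first bound follows from (6.1). It gives $\|\dot V\|_{L^2}\le C\sqrt N$ and $\|V\|_{L^2}\le C/\sqrt N$, hence $\|V\|_N\le C$. Next,
$$V_A=\int_0^tV\times dW+\tfrac12W\times V .$$
Insert $W=W^<+W^>$ and integrate by parts in the second piece. The result is a function of bounded variation plus products of paths of bounded norm.

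The kernel $k_N(t)=\frac1{2\pi}\sum_ll^{-1}F(l/N)e^{ilt}$ is real and bounded. It satisfies $k_N(0)\to1/4$ and $\|k_N\|_{L^2(-1,1)}^2=O(1/N)$. To leading order,
$$V(t)=-i\chi(t)\int k_N(t-s)\chi(s)\,dW(s).$$
Thus $V(t)$ and $V_A(t)$ have variance $O(1/N)$, and $EV_A(t)\to\int_0^t\chi^2$. They are Gaussian polynomials whose increments have second moment $O(|t-s|)$. Kolmogorov's criterion makes the convergence uniform.

ii) By (3.4) and (3.6), $dW^{\rm out}=dW'+(a+a')\,dt$, where
$$dW'=-n^2\,d\bar W,\qquad a=2n(\alpha r-n\cdot b)-2rp\,n^\perp,$$
and $a'$ is Lipschitz. We have $\|W'\|_N+\|a\|_N\le C$. The coefficient sequences $(Z_l)$ of the three terms have $\ell^2$-norms $O(N^{1/2})$, $O(N^{-1/2})$ and $O(N^{-1})$. Hence
$$I(W^{\rm out})=I(W')+\sum_lF(l/N)\,Z_l(W')\cdot Z_l\Big(\int a\,dt\Big)+o(1), \tag{6.2}$$
and the sum is bounded.

Complex conjugation changes the sign of $I$. So $I(W')+I(W)$ is the quadratic form in $\dot W$ with kernel
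$$\tfrac i2\,\chi(t)\chi(s)\,k_N'(t-s)\big(n(t)^2\,\bar n(s)^2-1\big).$$
Since $n\in C^1$, Schur's test shows that this kernel, its first derivatives, and its mixed second derivative define operators of norms $O(1/N)$, $O(1)$ and $O(N)$. By (6.1) the form is bounded. It is also Lipschitz in $n\in C^1$, uniformly in $N$. For nonrandom $n$ it has mean zero and variance $O(1/N)$. Since $C^1$ is separable, it tends to zero for random $n$ too.

An integration by parts turns the sum in (6.2) into
$$\sum_ll^{-1}F(l/N)\,Z_l(W')\cdot Z_l(-ia)+o(1).$$
This is a double integral with kernel $\chi(t)\chi(s)k_N(t-s)$. By Itô's formula it tends to $\frac14\int\chi^2\,d\langle W'\cdot(-ia)\rangle$, as for the Fourier estimator of covariation in [16]. Put $d\beta_1=n\cdot dW$ and $d\beta_2=n^\perp\!\cdot dW$. Up to terms in $dt$,
$$dW'=-n\,d\beta_1+n^\perp d\beta_2,\qquad -i\,da=-2n\,(p\,d\beta_1+r^2d\beta_2)+\text{const}\cdot n^\perp d\beta_1 .$$
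The covariation is therefore $4p\,dt$. $\square$

## 7. The Maxwell distribution of the momenta

**Proposition 7.1.** *In every limit point of $\bar\mu_S$, the $p_j$ are independent standard Gaussians, independent of $(\eta,r,\theta,Y)$.*

*Proof.* Let $\phi$ be a smooth function, bounded with all its derivatives, of finitely many of the variables $\eta_k$, $q_k$, $\xi_k(\dot h)$. Choose $R$ so that all the functions $h$ are supported in $(-R+1,R-1)$.

By (3.1) and (3.2), $\phi(X(\delta))$ depends only on finitely many $\xi_k(\dot h(\cdot-\delta))$ and on the positions and paths $q_k$ of a finite set $B\ni0$ of rotators. Multiplying by a cutoff, assume that $\phi$ vanishes unless $(r_k,p_k)_{k\in B}$ lies in a bounded set. We shall prove that
$$\bar\mu_S(p_0\phi-\partial_{p_0}\phi)\to0 . \tag{7.1}$$
In a limit point the cutoff can be removed, since second moments are finite. Then (7.1) and Lemma 4.2 give the proposition.

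We work in the truncated system on $\Lambda$. Let $\phi_j$ be the translate of $\phi$. Write $\langle\!\langle\cdot\rangle\!\rangle$ for the expectation on $\Omega_S$, averaged over $0\le t\le S$ and over the sites $j$ with $j+B\subset\Lambda$.

Every law used below has entropy $O(|\Lambda|)$ relative to $g_\Lambda$. By Lemma 3.2, its local marginals, averaged over $j$, have bounded entropy relative to $\lambda$. So by (3.8), events of small $\lambda$-probability have small averaged probability, and variables with a bounded exponential moment have bounded averages.

We fix a small $\delta$ and let $S\to\infty$. The symbol $\approx$ denotes equality up to an error whose upper limit as $S\to\infty$ tends to zero with $\delta$.

*Step 1. Choice of the window.* For $a\le t\le b$, let $\mathcal F_{a,b}$ be generated by $\eta$, $q(t)$, and the signal $\xi$ of $Y(t)$ restricted to $[a-t,b-t]$. These data determine $q$ on $[a,b]$. By (3.2), $\mathcal F_{a,b}$ therefore does not depend on $t$, up to null sets.

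Let $\mathcal E(a,b)\le C|\Lambda|$ be the entropy of the truncated process on $\mathcal F_{a,b}$, relative to the process started from $g_\Lambda$. Put
$$\Delta^+(t,\tau)=\mathcal E(t-\tau,t+R)-\mathcal E(t-\tau,t),\qquad\Delta^-(t,\tau)=\mathcal E(t-R,t+\tau)-\mathcal E(t,t+\tau).$$
Both are nonnegative. A shift of $t$ gives
$$\int_0^S\Delta^+(t,\tau)\,dt=\int_0^S\big[\mathcal E(t-\tau-R,t)-\mathcal E(t-\tau,t)\big]dt+O(|\Lambda|),$$
and similarly for $\Delta^-$. The sum over the multiples $\tau$ of $R$ in $[\sqrt S,S]$ telescopes and is $O(S|\Lambda|)$. The sum of $1/\tau$ over these values is at least $c\log S$. Hence, for one such $\tau$,
$$\frac1{S|\Lambda|}\int_0^S\big[\Delta^+(t,\tau)+\Delta^-(t+\delta,\tau)\big]dt\le\frac C{\tau\log S}=o(1/N). \tag{7.2}$$
Fix this $\tau$ in (4.1).

*Step 2. Cutoffs.* Let $W_k,A_k,W_k^*,A_k^*$ be the paths of Section 3.1 for the interval $[t,t+\delta]$. Put $I_j=I(W_j)$ and
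$$\Phi_j=\phi_j(X(t+\delta))\prod_{k\in j+B}\kappa(\|W_k\|_N)\,\kappa(\|A_k\|_N)\,\kappa(\|W^*_k\|_N)\,\kappa(\|A^*_k\|_N).$$
Where $\Phi_j\ne0$, the variables $q_k$, $k\in j+B$, are bounded at both ends of the interval. So Section 6 applies in both time directions.

Regard $\Phi_j$ as a function of $Y=Y(t)$, for fixed $\eta$ and $q(t)$. For $D\in\mathcal H$, let $d_j(D)$ be the $L^2$-norm of the signal of $D$ on $(-R,R)\times(j+B)$. Section 6 and the boundedness of the covariance on a finite time interval give, uniformly in $N$,
$$|\Phi_j(Y+D)-\Phi_j(Y)|\le Cd_j(D),\qquad\sum_jd_j(D)^2\le C\|D\|^2 . \tag{7.3}$$

*Step 3. Resampling.* Keep $\eta$, $q(t)$ and $\Pi Y$, and replace $(1-\Pi)Y$ by an independent copy distributed as under $\gamma$. We mark the resulting quantities with a tilde. The new law has entropy $\mathcal E(t-\tau,t)$.

The Gaussian transport inequality [8] couples a law of entropy $\Delta$ to the Gaussian law by a Cameron–Martin shift $D$ with $E\|D\|^2\le2\Delta$. Apply it on $\mathcal F_{t-\tau,t+R}$, conditionally on $\mathcal F_{t-\tau,t}$. By (7.2) and (7.3),
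$$\langle\!\langle d_j^2\rangle\!\rangle=o(1/N).$$

Where $\Phi_j\ne0$ we have $\sum_l|Z_l|^2\le CN$, and so $|I_j|\le CN$. Hence
$$|\Phi_jI_j-\tilde\Phi_j\tilde I_j|\le Cd_j\big(\sqrt N+|I_j|\wedge N+|\tilde I_j|\wedge N\big).$$
Under $\lambda$, $I_j$ is a centred Gaussian quadratic form, because $F$ is odd. Its operator norm is $O(1)$ and its Hilbert–Schmidt norm is $O(\sqrt N)$. So a small multiple of $(|I_j|\wedge N)^2/N$ has a bounded exponential moment. Cauchy–Schwarz now gives
$$\langle\!\langle\Phi_jI_j\rangle\!\rangle=\langle\!\langle\tilde\Phi_j\tilde I_j\rangle\!\rangle+o(1). \tag{7.4}$$

*Step 4. Integration by parts.* In this step we use the resampled law and omit the tilde. Let $Z^i$ run over the real and imaginary parts of the $Z_l(W_j)$, with weights $F_i=F(l/N)$. Let $e_i\in\mathcal H$ be the corresponding vectors, obtained by applying $J$ to $\chi_l/\sqrt{2\pi}$ or $i\chi_l/\sqrt{2\pi}$ at site $j$. Put $e_i'=(1-\Pi)e_i$. By (3.3),
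$$Z^i=\bar Z^i+\langle e_i',Y\rangle,\qquad\bar Z^i=\langle\Pi e_i,Y\rangle+O(N^{-\infty})\sum_kG_{jk}|r_k| .$$
By Proposition 5.1, the form $\sum_{j,i}\langle\Pi e_i,Y\rangle^2$ has norm $O(\epsilon_S^2)$ and trace $O(\epsilon_S^2|\Lambda|)$. So (3.8) gives $\langle\!\langle|\bar Z|^2\rangle\!\rangle=o(1)$.

Let $E'$ denote expectation over the resampled variables. Gaussian integration by parts applies to Lipschitz functions and gives
$$2E'[\Phi_jI_j]=\sum_iF_i\bar Z^iE'[\Phi_jZ^i]+E'[\Phi_j]\sum_iF_i\|e_i'\|^2+\sum_iF_iE'[Z^i\partial_{e_i'}\Phi_j].$$
A second integration by parts and (7.3) bound the first sum by $C(|\bar Z|^2+|\bar Z|)$. The second sum is $O(\epsilon_S^2)$, because $\sum F_i\|e_i\|^2=0$.

The third sum is $2E'[\partial_{(1-\Pi)D_j}\Phi_j]$, where $D_j=\frac12J\dot V$ at site $j$. On the support of $\Phi_j$, Proposition 5.1 and Lemma 6.1 give $\|\Pi D_j\|=O(\epsilon_S)$. Therefore
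$$\langle\!\langle\Phi_jI_j\rangle\!\rangle=\langle\!\langle\partial_{D_j}\Phi_j\rangle\!\rangle+o(1).$$

By (3.1), the direction $D_j$ changes $(W_j,A_j)$ by $(V,V_A)+o(1)$. It changes the other $(W_k,A_k)$ and the functionals $\xi_k(\dot h)$ by $o(1)$. By Lemma 6.1, $\partial_{D_j}\Phi_j$ is bounded uniformly in $N$. We may therefore discard events whose probability tends to zero as $S\to\infty$.

For small $\delta$, we may thus assume on the support of $\Phi_j$ that all the seminorms $[\cdot]_N$ are below $1$. The cutoffs then depend only on the uniform norms. We may also assume that $(V,V_A)$ is uniformly close to $(0,\int_0^\cdot\chi^2)$. Now $\partial_{D_j}\Phi_j$ is bounded independently of $\delta$.

Outside an event whose probability tends to zero with $\delta$, all the uniform norms are below $1$, and the cutoffs are constant. By (3.5), the perturbation $(0,\int_0^\cdot\chi^2)$ changes $p_j(t+\delta)$ by $1+O(\delta)$ and the other arguments of $\phi_j$ by $O(\delta)$. Hence
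$$\langle\!\langle\partial_{D_j}\Phi_j\rangle\!\rangle\approx\langle\!\langle\Phi_j'\rangle\!\rangle,$$
where $\Phi_j'$ is defined like $\Phi_j$, with $\partial_{p_0}\phi$ in place of $\phi$. It also satisfies (7.3), so its average changes by $o(1)$ when we return to the original law. Together with (7.4), this gives
$$\langle\!\langle\Phi_jI(W_j)\rangle\!\rangle\approx\langle\!\langle(\partial_{p_j}\phi_j)(X(t+\delta))\rangle\!\rangle \tag{7.5}$$
under the original law.

*Step 5. The reversed direction.* Repeat Steps 3 and 4 backwards from time $t+\delta$, using $\Delta^-$, $W^*$ and the reflected $\chi$. Now $\phi_j$ is a function of the starting variables $q_k$ and $\xi_k(\dot h)$. Its derivative in the direction $D_j$ is $o(1)$. Thus
$$\langle\!\langle\Phi_jI(W_j^{\rm out})\rangle\!\rangle\approx0 . \tag{7.6}$$
By Lemma 6.1 ii) and (3.5), the sum of the left sides of (7.5) and (7.6) is
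$$\approx\Big\langle\!\!\Big\langle\Phi_j\int\chi^2p_j\Big\rangle\!\!\Big\rangle\approx\langle\!\langle(p_j\phi_j)(X(t+\delta))\rangle\!\rangle .$$
So $\langle\!\langle(p_j\phi_j-\partial_{p_j}\phi_j)(X(t+\delta))\rangle\!\rangle\approx0$.

This integrand is bounded, so the restriction to $\Omega_S$ can be dropped. For all but a fraction $O(1/S)$ of the sites, the truncated and infinite systems agree up to time $S+1$. By S1 and the arbitrariness of $\delta$, we obtain (7.1). $\square$

## 8. The Gibbs property

**Proposition 8.1.** *Let $\nu$ be stationary and satisfy S0–S2. Suppose that its momenta are as in Proposition 7.1. Then $\nu=g$.*

*Proof.* Let $\hat\nu$ be the marginal of $\nu$ on all variables except the momenta.

*Step 1. Prescribed rotation.* Let $\vartheta\in C_0^\infty(0,\delta)$ be real. Discard the equations for the momenta, prescribe $\theta_0(t)=\theta_0+\vartheta(t)$, and keep the other angles constant. The remaining equations are linear. Let $U_\vartheta$ be their time-$\delta$ map, and put $\mathcal W=\int\dot\vartheta\,r_0\,n_0^\perp\!\cdot f_0\,dt$. We claim an identity of Jarzynski type [13]:
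$$\hat\nu\big(e^{\mathcal W}\,\Psi\circ U_\vartheta\big)=\hat\nu(\Psi). \tag{8.1}$$

Divide $[0,\delta]$ into short steps. At the start of each step, let $c$ be the current value of $\dot\vartheta$. Draw $p_0$ from $N(c,1)$ and the other $p_k$ from $N(0,1)$. Run the true dynamics for one step, multiply by the weight $e^{c(p_0^{\rm end}-p_0^{\rm start})}$, and forget the momenta.

The factor $e^{-cp_0^{\rm start}}$ turns $N(c,1)$ into $e^{-c^2/2}N(0,1)$. The factor $e^{cp_0^{\rm end}}$ integrates to $e^{c^2/2}$. By stationarity of $\nu$, each weighted step preserves $\hat\nu$.

Now let the step tend to zero. By (3.4), $r_k$ stays bounded in probability, and the variation of $p_k$ within the steps tends to zero. By the law of large numbers, the angles converge uniformly to the prescribed ones. Hence the state and the total weight converge in probability to $U_\vartheta X$ and $e^{\mathcal W}$.

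Fatou's lemma gives "$\le$" in (8.1) for continuous local $\Psi\ge0$, and so as an inequality of measures. The same argument backwards in time applies to $U_\vartheta^{-1}$ with the inverse weight. This gives the opposite inequality, and (8.1) follows.

In particular, $\hat\nu$ is invariant under the *frozen flow*, in which all angles are constant. The proof of (8.1) also applies to the one-rotator measure $g_{\{0\}}$.

*Step 2. The local density.* The map $\Sigma_\vartheta=U_0^{-1}U_\vartheta$ involves only the variables within distance $\delta$ of $x_0$. It is the same in the infinite and the one-rotator systems, and so is $\mathcal W$.

Take a large cube $Q$. Consider the reference measure under which $(\eta_0,q_0,\psi,v)$ is distributed as under $g_{\{0\}}$, and the other $(\eta_k,q_k)$ are independent and distributed as under $\lambda$. Let $\rho$ be the density of $\hat\nu$ on $\mathcal B_Q$ with respect to it. By (8.1) for both measures, $\rho\circ\Sigma_\vartheta=\rho$.

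Replace $\rho$ by its minimum with an arbitrary constant. Fix $\eta$, all the angles, and $r_k$ for $k\ne0$. By rotation symmetry take $\theta_0=0$. What remains is the Gaussian measure of $(r_0,Y)$ for one frozen rotator, with expectation $E$. A dot denotes the derivative along its frozen flow.

The processes $r(t)=r_0(t)$ and $s(t)=\operatorname{Im}f_0(t)$ are stationary, Gaussian and independent. The covariance of $s$ is $2\delta_0+\sigma$. By (3.4), the covariance $\mathcal R$ of $r$ satisfies
$$\mathcal R'(t)+\alpha\mathcal R(t)+\int_0^t\sigma(t-t')\mathcal R'(t')\,dt'=0\quad(t>0),\qquad\mathcal R(0)=1/\alpha .$$
For small $\delta$, therefore, $\mathcal R'$ is smooth and nonzero on $0<|t|\le\delta$.

For linear functionals put $\{\ell,\ell'\}=E[\ell\dot\ell']$, and extend this Poisson bracket by the Leibniz rule. Put
$$D_{\mathcal Q}\Phi=\{\Phi,\mathcal Q\}-\dot{\mathcal Q}\,\Phi .$$

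To first order, a rotation by $\vartheta$ adds the source $i\vartheta r$ to $z_0$, and the force $\vartheta s$ to the equation $\alpha r=\operatorname{Re}f_0$. Pull the effects back to time $0$. By (3.2), a source $ih$ changes $\ell$ by $\{\ell,s(h)\}$. A force $h$ supplies energy at the rate $h\dot r$; by polarization, it changes $\ell$ by $\{\ell,r(h)\}$.

Hence the first variations of $\Phi\circ\Sigma_\vartheta$ and $\mathcal W$ are $\{\Phi,\mathcal Q_\vartheta\}$ and $-\dot{\mathcal Q}_\vartheta$, where $\mathcal Q_\vartheta=\int\vartheta\,rs\,dt$. We may differentiate the identity $E[\rho\,e^{\mathcal W}\Phi\circ\Sigma_\vartheta]=E[\rho\,\Phi]$, since $\rho$ is bounded and $\mathcal W$ is a small Gaussian quadratic form. This gives, for $\mathcal Q=\mathcal Q_\vartheta$,
$$E[\rho\,D_{\mathcal Q}\Phi]=0 \tag{8.2}$$
for all polynomials $\Phi$ in linear functionals $\ell$ with $\dot\ell\in L^2$.

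*Step 3. Brackets.* Let $\mathfrak l$ be the space of Gaussian polynomials $\mathcal Q$ of degree at most two, modulo constants, that have $\dot{\mathcal Q}\in L^2$ and satisfy (8.2). It is closed under $L^2$-convergence of $(\mathcal Q,\dot{\mathcal Q})$.

Call $\mathcal Q$ *regular* if $\ell\mapsto\{\ell,\mathcal Q\}$ is bounded in $L^2$. Then $D_{\mathcal Q}$ is minus the adjoint of the derivation $\{\cdot,\mathcal Q\}$, and it acts boundedly on polynomials of each fixed degree. So (8.2) extends to all of them. Since $[D_{\mathcal Q},D_{\mathcal Q'}]=D_{\{\mathcal Q',\mathcal Q\}}$, the bracket of two regular elements of $\mathfrak l$ lies in $\mathfrak l$.

For $h$ supported in $(0,\delta)$, the $L^2$-norms of $r(h)$ and $s(h)$ are at most $C\|h\|_{H^{-1}}$ and $C\|h\|_{L^2}$. It follows that $\mathcal Q_\vartheta$, $\int\vartheta r^2dt$ and $r(h)$ are regular for smooth $\vartheta,h$.

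The brackets $\{\mathcal Q_\vartheta,\mathcal Q_{\vartheta'}\}$, together with linearity and continuity, show that
$$\iint k(t,t')\big[(2\delta_0'+\sigma')(t-t')\,r(t)r(t')+\mathcal R'(t-t')\,s(t)s(t')\big]dt\,dt'\in\mathfrak l$$
for every $k\in C_0^\infty((0,\delta)^2)$. The time derivative acts on this expression as $-(\partial_t+\partial_{t'})$ on $k$. Take $k=\vartheta(t)(t-t')\kappa(|t-t'|/\epsilon)$ and let $\epsilon\to0$. Only the term with $\delta_0'$ survives, so $\int\vartheta r^2dt\in\mathfrak l$.

The brackets of these new elements give $\iint k\,\mathcal R'(t-t')\,r(t)r(t')\,dt\,dt'\in\mathfrak l$. Take
$$k=h(t)h(t')\big(1-\kappa(|t-t'|/\epsilon)\big)/\mathcal R'(t-t').$$
In the limit $\epsilon\to0$ we get $r(h)^2\in\mathfrak l$.

Put $\ell=r(h)$. Since $D_{\ell^2}\Phi=2\ell D_\ell\Phi$ and $D_\ell$ commutes with multiplication by $\ell$, we have $E[\rho\,\ell^nD_\ell\Phi]=0$ for all $n\ge1$. Polynomials vanishing at zero are dense in the $L^4$-space of a Gaussian variable. Hence $r(h)\in\mathfrak l$.

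Finally, $\{r(h),\mathcal Q_\vartheta\}=s(\vartheta\cdot(\mathcal R'*h))$. Choose $h\ge0$ supported to the left of $\operatorname{supp}\vartheta$. Then $\mathcal R'*h$ does not vanish on $\operatorname{supp}\vartheta$. So $s(h')\in\mathfrak l$ for all $h'\in C_0^\infty(0,\delta)$.

*Step 4. The field is Gaussian.* For linear $\ell$, (8.2) says that $\rho$ is invariant under translations along the vector $e$ representing $\dot\ell$. For $\ell=r(h)$ or $s(h)$, this vector is the response found in Step 2. It is supported within distance $\delta$ of $x_0$. The truncation level and $Q$ were arbitrary, so
$$\hat\nu\big(\Psi(X+e)\big)=\hat\nu\Big(\Psi(X)\,e^{(e,X)-(e,e)/2}\Big). \tag{8.3}$$
Here $(\cdot,\cdot)$ is the energy scalar product of the infinite frozen system. For $e$ of bounded support it is local, and in the present case $(e,X)=\dot\ell(X)$.

Formula (8.3) is preserved by linear combinations, by lattice shifts, and by the frozen flow. Apply it to functions $\Psi$ of $(\eta,\theta)$ alone. It shows that, given $(\eta,\theta)$, the time derivatives of $r_j(t)$ and $s_j(t)=n_j^\perp\!\cdot f_j(t)$ along the frozen flow are jointly Gaussian, for all $j\in\mathbb Z^3$ and $t\in\mathbb R$. Their law is the same as under the Gaussian measure of $(r,Y)$ defined by the frozen energy.

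These derivatives determine the tempered state $(r,Y)$. Indeed, if they all vanish, then $z_j$ and $f_j$ are constant. By (3.2), $Y$ evolves freely and all $\xi_j$ are constant. Lemma 4.2 gives $Y=0$. Then $\alpha r_j=\sum_kG_{jk}\,n_j\cdot z_k$, and E2 gives $r=0$.

So, given $(\eta,\theta)$, the pair $(r,Y)$ has exactly this Gaussian law. In particular $Y$ has law $\gamma$ and is independent of $(\eta,q)$. Also, for smooth cylinder functions $\phi(\eta,r,\theta)$ of compact support,
$$\nu(\partial_{r_j}\phi)=\nu(\phi\,\partial_{r_j}H). \tag{8.4}$$

*Step 5. The angles.* Since $Y$ is independent of $q$, any finitely many of the processes $\int_0^t\xi_j$ are Brownian motions plus adapted drifts that tend to zero in $L^2$ as $t\to0$. Itô's formula at $t=0$ and stationarity give $\nu(\mathcal L\Phi)=0$ for smooth cylinder functions $\Phi(\eta,q)$ of compact support, with $\mathcal L$ as in (3.7).

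Take $\Phi=\phi\,h(p_j)$ with $h$ odd and $E[p_jh(p_j)]\ne0$. Since $E[p_jh(p_j)]=E[h'(p_j)]$, we obtain
$$\nu(\partial_{\theta_j}\phi)=\nu(\phi\,\partial_{\theta_j}H). \tag{8.5}$$
Equations (8.4) and (8.5) say that the conditional density of $(r_j,\theta_j)$, given everything else, is proportional to $e^{-H}$. By S1 and S2, the conditional moments given $\eta$ grow at most polynomially in $j$. The uniqueness stated in Section 2.2 gives $\nu=g$. $\square$

## 9. Convergence to equilibrium

**Proof of Theorem B.** Let $\nu$ be stationary and satisfy S0–S2. Propositions 7.1 and 8.1, with $\mu_0=\nu$, give $\nu=g$. Proposition 3.3, applied to $\mu_0=\lambda$, shows that such a measure exists. $\square$

**Proof of Theorem A.** By Proposition 3.3 and Theorem B, $\bar\mu_S\to g$ on bounded local functionals. Let $\Psi_n$ be the average of the translates of $\Psi$ over a cube of side $n$. Since $\mu_t$ is translation-invariant,
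$$\frac1S\int_0^S|\mu_t(\Psi)-g(\Psi)|\,dt\le\bar\mu_S\big(|\Psi_n-g(\Psi)|\big)\to g\big(|\Psi_n-g(\Psi)|\big),\qquad S\to\infty .$$
The last quantity tends to zero as $n\to\infty$, because $g$ is ergodic under lattice shifts. This proves the first assertion.

A diagonal argument gives one exceptional set of density zero for any countable family of functionals. The local densities of $\mu_t$ are uniformly integrable, so a suitable countable family suffices for all bounded local $\Psi$. $\square$
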